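\documentclass[11pt, a4paper, reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz-cd}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{theoremm}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{deff}[theoremm]{Definition}
\newtheorem{cons}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remmark}[theoremm]{Remark}

\newcommand{\E}{\mathbb E_\infty}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\F}{\mathbf F}
\newcommand{\BP}{\mathrm{BP}}
\newcommand{\KU}{\mathrm{KU}}
\newcommand{\CP}{\mathbf{CP}^\infty}
\newcommand{\Mn}{\mathcal M^{\mathrm{or},\le n}_{\mathrm{FG}}}
\newcommand{\wR}{\widehat R}
\newcommand{\oR}{\overline R}
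\newcommand{\ot}{\otimes}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Gal}{Gal}

\title[Commutative Johnson--Wilson theories]{Commutative Johnson--Wilson theories\\ and affine charts on the moduli stack\\ of oriented formal groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, at every prime and every height, Johnson--Wilson theory $E(n)$ admits an $\E$-ring structure for a suitable choice of generators. For $n\ge 2$, no such structure refines the ring spectrum defined by the Hazewinkel generators. We also construct an even periodic $\E$-ring with coefficients $\Z[u_1,\ldots,u_{n-1}][u^{\pm1}]$ which has height $n$ at all primes at once. In particular, the moduli stack of oriented formal groups of height $\le n$ is covered by an affine space. The main new ingredient is an algebraization theorem for lifts of Frobenius.
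\end{abstract}

\maketitle

\section*{Introduction}

In \cite{Gregoric}, Gregoric identifies the $E(n)$-local stable category with the quasi-coherent sheaves on the non-connective spectral stack $\Mn$ of oriented formal groups of height $\le n$. The chart through which he studies this stack is the Lubin--Tate spectrum $E_n$, whose coefficients form a power series ring.

The underlying ordinary stack has a much smaller chart, given by the polynomial coefficient ring of Johnson--Wilson theory. To use such a chart in spectral algebraic geometry, one needs Johnson--Wilson theory to be an $\E$-ring. In this paper we show that this can always be arranged.

\subsection*{Background on Johnson--Wilson theory}

Fix a prime $p$, and let $v_1,v_2,\ldots$ be the Hazewinkel generators of $\BP_*$. The classical spectrum $E(n)$ is obtained from $\BP$ by inverting $v_n$ and killing $v_{n+1},v_{n+2},\ldots$. The second step depends on the choice of generators, which leads to the following notion.

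\begin{deff}\label{def form}
A \textit{form of $E(n)$} is a homotopy commutative ring spectrum $E$, with a map of ring spectra $\BP\to E$ which induces an isomorphism
$$
\Z_{(p)}[v_1,\ldots,v_n][v_n^{-1}]\cong\pi_*(E).
$$
\end{deff}

Equivalently, $E$ is the Landweber exact theory obtained from $\BP[v_n^{-1}]$ by killing polynomial generators $v_j-a_j$ for $j>n$, where $a_j\in\Z_{(p)}[v_1,\ldots,v_n^{\pm1}]$.

Whether $E(n)$ can be made into an $\E$-ring is a basic case of the realization problem for Landweber exact theories \cite{Goerss}. The previous results that we know of are as follows.
\begin{itemize}
\item The answer is positive for $n=1$, see \cite{BR}. For $n=2$, there are $\E$-forms at $p=3$ by Hill--Lawson \cite{HL} and at $p=2$ by Lawson--Naumann \cite{LN}. They come from particular Shimura and modular curves.
\item At all heights, the answer is positive after a completion. The $K(n)$-localization of $E(n)$ has a unique $\E$-structure \cite{GH}, \cite{BR}. Lawson \cite{Lawson displays} constructed an $\E$-structure after completing only at $(p,v_1)$.
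\item Without completion, Hahn--Wilson \cite{HW} construct $\mathbb E_3$-forms of $\BP\langle n\rangle$, and hence of $E(n)$.
\item The connective analogue has a negative answer: $\BP\langle n\rangle$ is not an $\E$-ring for $n\ge 4$, by Lawson \cite{Lawson BP} and Senger \cite{Senger}.
\end{itemize}

\subsection*{Affine charts and the main results}

Our first result answers the question at all heights and primes.

\begin{theoremm}[Theorems \ref{local theorem} and \ref{negative theorem}]\label{Main 1}
Let $p$ be a prime and $n\ge 1$.
\begin{enumerate}[label=(\roman*)]
\item There exists an $\E$-ring which is a form of $E(n)$.
\item If $n\ge 2$, the classical form of $E(n)$, in which the Hazewinkel generators $v_j$ vanish for $j>n$, admits no $\E$-structure refining its homotopy ring structure.
\end{enumerate}
\end{theoremm}

The construction is flexible enough to be performed at all primes simultaneously. This gives an analogue of complex K-theory at every height.

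\begin{theoremm}[Theorem \ref{integral theorem}, Corollary \ref{chart corollary}]\label{Main 2}
For every $n\ge 1$, there exists an even periodic Landweber exact $\E$-ring $\mathcal E_n$ with
$$
\pi_*(\mathcal E_n)\cong\Z[u_1,\ldots,u_{n-1}][u^{\pm1}],\qquad |u_i|=0,\quad |u|=2,
$$
such that the following hold for every prime $p$.
\begin{enumerate}[label=(\roman*)]
\item There is a $p$-typical orientation of $(\mathcal E_n)_{(p)}$ for which $v_i=u_iu^{p^i-1}$ for $i<n$, and $v_n=u^{p^n-1}$.
\item The map $\Spec((\mathcal E_n)_{(p)})\to\Mn$ is faithfully flat.
\end{enumerate}
\end{theoremm}

The topological automorphic forms of Behrens--Lawson \cite{BL} are constructed $p$-adically. To our knowledge, no even periodic Landweber exact $\E$-ring of finite type over $\Z$, and of height $n\ge 3$ at every prime, was previously known.

\begin{proof}[Sketch of proof]
Following Lawson, we start with an even periodic $\E$-ring $A$ whose degree zero part is, up to an unramified extension, the ring
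$$
\wR=\Z_p[z_1,\ldots,z_{n-1}]^\wedge_{(p,z_1)}.
$$
Here $z_1$ lifts the Hasse invariant. To undo the completion at $z_1$, we must glue in an $\E$-ring along the ordinary locus $z_1\ne0$. This requires the $K(1)$-local power operation $\psi$ to preserve the $p$-completed Laurent polynomials in the $z_i$.

It does not, which accounts for point (ii) of Theorem \ref{Main 1}. However, the matrix $\frac1p(\partial\psi(z_i)/\partial z_j)$ is invertible. We prove that every lift of Frobenius with this property becomes algebraic after a change of coordinates on $\wR$, which can be taken arbitrarily close to the identity. Thus we keep $A$, but choose a different polynomial subring of $\wR$. We then construct the ordinary part by generators and relations, and glue.
\end{proof}

\begin{remmark}
The strategy of gluing along the ordinary locus, with stability under $\psi$ as the criterion, is the one used at height two by Lawson--Naumann \cite{LN}. The presentation of $K(1)$-local $\E$-rings by generators and relations follows Hopkins \cite{Hopkins}. The new step is the algebraization. It may be viewed as an analogue of Tougeron's implicit function theorem \cite{Tougeron} for an equation involving a $p$-derivation.
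\end{remmark}

\begin{remmark}
Our forms of $E(n)$ depend on choices. The elements $a_j$ are allowed to involve $v_n^{-1}$, so there is no conflict with the results on $\BP\langle n\rangle$. We do not address whether different forms of $E(n)$ have equivalent underlying spectra.
\end{remmark}

\subsection*{Outline of the paper}

For $n=1$ the theorems are realized by $\KU$ and its Adams summand, so we assume $n\ge2$ from now on.

\subsubsection*{Section 1}
We construct the $\E$-ring $A$, and compute the derivative of its power operation $\psi$ in terms of a Kodaira--Spencer matrix.

\subsubsection*{Section 2}
This section is purely algebraic. We prove the algebraization theorem, first for $\psi$ and then for the formal group law.

\subsubsection*{Section 3}
We construct the ordinary part of the chart, and prove the main theorems.

\section{A chart around the non-ordinary locus}\label{Section 1}

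\subsection{Conventions}

Fix a prime $p$. Set $N=p^n-1$, $k=\F_{p^n}$, $W=W(k)$ and $\Gamma=k^\times\rtimes\Gal(k/\F_p)$.

An element of a $W$-module with a semilinear $\Gamma$-action is \textit{homogeneous of weight} $w\in\Z/N$ if it is fixed by the Galois group, and each $\zeta\in k^\times$ acts on it by $[\zeta]^w$. By Galois descent, such modules are the same as $\Z/N$-graded $\Z_p$-modules, and their higher $\Gamma$-cohomology vanishes.

We will work with the rings
$$
\wR=\Z_p[z_1,\ldots,z_{n-1}]^\wedge_{(p,z_1)},\qquad
\oR=\wR/p,\qquad
\wR^\circ=\wR[z_1^{-1}]^\wedge_p,
$$
and abbreviate $x=z_1$. Thus $\oR=\F_p[z_2,\ldots,z_{n-1}][[x]]$. We give $z_i$ the weight $1-p^i$. The $z_i$ form a $p$-basis of $\oR$, so the $p$-completed modules of differentials of $\wR$ and $\wR^\circ$ are free on the $dz_i$.

For a matrix $\kappa$ over an $\F_p$-algebra, $\kappa^{(p)}$ denotes the matrix of $p$-th powers of its entries.

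\subsection{A $p$-divisible group}

The following construction is a crystalline version of the display used by Lawson \cite{Lawson displays}. We give the details, since we need its Kodaira--Spencer matrix explicitly.

\begin{cons}\label{crystal}
Let $\phi$ be the lift of Frobenius on $\wR$ with $\phi(z_i)=z_i^p$. Let $M$ be the free $\wR$-module on $e_1,\ldots,e_n$, where $e_j$ has weight $p^{j-1}$. Define an invertible matrix $B$ by
$$
Be_j=e_{j+1}\quad(j<n),\qquad Be_n=e_1-\sum_{j=1}^{n-1}z_je_{j+1}.
$$
Then $B^{-1}e_1=\sum_{j<n}z_je_j+e_n$. Set $D=\diag(p,1,\ldots,1)$. Let $F:\phi^*M\to M$ have matrix $BD$, and let $V=pF^{-1}$.

We write $b$ for the submatrix of $B$ on the rows and columns $2,\ldots,n$, and set $\Delta=\diag(z_1^{p-1},\ldots,z_{n-1}^{p-1})$.
\end{cons}

\begin{lemma}\label{connection}
There is a unique connection $\nabla$ on $M$ for which $F$ is horizontal. It is integrable and topologically quasi-nilpotent. Define an $(n-1)\times(n-1)$ matrix $\kappa$ over $\oR$ by
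$$
\nabla e_1\equiv\sum_{i,j=1}^{n-1}\kappa_{ij}\,e_{i+1}\,dz_j\mod(p,e_1).
$$
Then
\begin{equation}\label{KS equation}
\kappa=1+x\,b\,\kappa^{(p)}\Delta.
\end{equation}
In particular, $\kappa$ is invertible.
\end{lemma}

\begin{proof}
For a connection matrix $C$, horizontality of $F$ means that
$$
C=-dB\,B^{-1}+\Theta(C),\qquad\Theta(C):=BD\,\phi^*(C)\,D^{-1}B^{-1}.
$$
Since $\phi^*(C)$ is divisible by $p$, the matrix $\Theta(C)$ is integral. Modulo $p$, the only entries of $D\phi^*(C)D^{-1}$ that can be nonzero are $\frac1p\phi^*(C_{i1})$ for $i\ge2$. The coefficient of $e_1$ in $B^{-1}e_1$ is $x$, so
\begin{equation}\label{Theta}
\Theta(C)e_1\equiv x\sum_{i\ge2}\tfrac1p\phi^*(C_{i1})\,Be_i\mod p.
\end{equation}
It follows that $\Theta^2(C)\equiv0$ modulo $(p,x)$ for every $C$. As $\Theta$ is $\phi$-semilinear, it is $(p,x)$-adically topologically nilpotent. Hence there is a unique solution $C$. Since $-dB\,B^{-1}e_1=\sum_je_{j+1}\,dz_j$, the congruence \eqref{Theta} gives \eqref{KS equation}.

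The curvature $K$ satisfies $K=BD\,\phi^*(K)\,D^{-1}B^{-1}$. The operator $\phi^*$ on $2$-forms is divisible by $p^2$, so $K$ is divisible by every power of $p$ and vanishes.

Finally, $M/p$ is an extension of $\mathrm{im}(V)$ by $\mathrm{im}(F)$. Both are subquotients of $\phi^*M/p$, and so have zero $p$-curvature. This gives quasi-nilpotence.
\end{proof}

By de Jong's theorem \cite[Main Theorem 1]{dJ}, the contravariant Dieudonn\'e functor is an equivalence between $p$-divisible groups and Dieudonn\'e crystals over $\Spf(\oR)$. Thus $(M,\nabla,F,V)$ is the crystal of a $p$-divisible group $G$ over $\oR$.

This group has height $n$ and dimension one. Its Hodge line $\omega$ is spanned by $e_1$, and $\kappa$ is its Kodaira--Spencer matrix. Verschiebung acts on $\omega$ by $x$, and Frobenius acts on $M/(p,e_1)$ by $b$. Since $F$ multiplies weights by $p$, the group $\Gamma$ acts on the pair $(k\ot\oR,G)$.

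\begin{lemma}\label{Hazewinkel}
The formal completion $\widehat G$ has a $p$-typical coordinate $t$, homogeneous of weight one, in which
$$
[p](t)=z_1t^p+_{\widehat G}\cdots+_{\widehat G}z_{n-1}t^{p^{n-1}}+_{\widehat G}t^{p^n}.
$$
\end{lemma}

\begin{proof}
We use two facts about a display $(P,Q,F,F_1)$. The formal completion of a $p$-divisible group is naturally isomorphic to the formal group attached to its display \cite[\S8]{Lau}. The Cartier module of that formal group is generated by $P$, subject to the relations that $F$ acts as it does on $P$, and that $y=V(F_1y)$ for $y\in Q$ \cite[Proposition 90]{Zink}.

The display of $G$ is the base change of $M^\vee$ along the Frobenius-equivariant map $\wR\to W(\oR)$, which sends $z_i$ to $[z_i]$. In the dual basis $\varepsilon_j$, it is given by
$$
F\varepsilon_1=[z_1]\varepsilon_1+\varepsilon_2,\qquad
F_1\varepsilon_j=[z_j]\varepsilon_1+\varepsilon_{j+1}\quad(1<j<n),\qquad
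F_1\varepsilon_n=\varepsilon_1.
$$
Hence the Cartier module has the $V$-basis $\gamma=\varepsilon_1$, with
$$
F\gamma=[z_1]\gamma+V[z_2]\gamma+\cdots+V^{n-2}[z_{n-1}]\gamma+V^{n-1}\gamma.
$$
Applying $V$ gives the stated $p$-series in the coordinate determined by $\gamma$. Homogeneity follows from naturality.
\end{proof}

\subsection{The associated $\E$-ring}

We use Lurie's theorem in the following form.

\begin{theorem}[{Lurie, \cite[Theorems 0.0.8, 3.0.11 and 6.0.3]{Elliptic 2}}]\label{Lurie}
Let $R_0$ be a Noetherian $F$-finite $\F_p$-algebra, and let $G_0$ be a nonstationary $p$-divisible group of dimension one over $R_0$. Then $G_0$ has a universal deformation over a Noetherian ring $R^{\mathrm{cl}}$, which surjects onto $R_0$ and is complete along the kernel.

There is an even weakly periodic $\E$-ring, functorial in $(R_0,G_0)$, whose $\pi_0$ is $R^{\mathrm{cl}}$ and whose formal group is the identity component of this deformation. For a connected $p$-divisible group over a perfect field, it is the Lubin--Tate spectrum.
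\end{theorem}

Here \textit{nonstationary} means that every nonzero tangent vector to $\Spec(R_0)$ gives a non-trivial first-order deformation of the corresponding fiber.

Given a $p$-typical orientation of an even periodic ring and a generator $u$ of $\pi_2$, we write $\bar v_j=v_j/u^{p^j-1}$.

\begin{prop}\label{A}
There is an even periodic $\E$-ring $A$ with an action of $\Gamma$, such that:
\begin{enumerate}[label=(\alph*)]
\item $\pi_*(A)\cong W\ot_{\Z_p}\wR[u^{\pm1}]$, where $u\in\pi_2(A)$ has weight one.
\item $A$ has a $\Gamma$-invariant $p$-typical orientation for which, modulo $p$, we have $\bar v_i\equiv z_i$ for $i<n$, $\bar v_n\equiv1$, and $\bar v_j\equiv0$ for $j>n$.
\item There is an $\E$-map $A\to E_n$ to the Lubin--Tate spectrum of the Honda formal group over $k$. On $\pi_0$ it is the completion at the origin, and modulo $p$ the universal deformation over $\pi_0(E_n)$ is the base change of $G$.
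\end{enumerate}
\end{prop}

\begin{proof}
Let $G_0$ be the restriction of $G$ to $R_0=k\ot\oR/x$. It is nonstationary because $\kappa$ is invertible. Let $A$ be the $\E$-ring given by Theorem \ref{Lurie}. Functoriality provides the $\Gamma$-action, and also the map in (c), by restriction to the origin.

The deformation $G$ of $G_0$ is classified by a map $R^{\mathrm{cl}}/p\to k\ot\oR$. The completion of $R^{\mathrm{cl}}$ at a maximal ideal is the universal deformation ring of the corresponding fiber of $G_0$. It is therefore a power series ring in $n-1$ variables over a ring of Witt vectors.

Since $\kappa$ is invertible, Grothendieck--Messing theory shows that the classifying map is an isomorphism on all completed local rings at maximal ideals. Both rings are complete along the kernels of their maps to $R_0$, so the map is an isomorphism. Likewise, $R^{\mathrm{cl}}$ is $p$-torsion free. Lifting the $z_i$, and the generator $dt$ of $\omega$, to homogeneous elements gives (a).

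The ring $A^{h\Gamma}$ is even, so it has a $p$-typical orientation. Modulo $p$, this differs from the coordinate of Lemma \ref{Hazewinkel} by a strict isomorphism with $\Gamma$-invariant coefficients. Lifting these coefficients gives (b), since the generators $v_j$ agree modulo $p$ with the coefficients of the $p$-series in that lemma \cite[A2.2]{Ravenel}.
\end{proof}

\subsection{The power operation on the ordinary locus}

Recall from \cite{Hopkins} that $\pi_0$ of a $K(1)$-local $\E$-ring is naturally a $\delta$-ring. That is, it has an operation $\delta$ for which $\psi(a)=a^p+p\delta(a)$ is a ring endomorphism.

Set $A^\circ=L_{K(1)}A\simeq A[x^{-1}]^\wedge_p$, so that $\pi_*(A^\circ)=W\ot\wR^\circ[u^{\pm1}]$. The operation $\psi$ commutes with $\Gamma$ and is the Frobenius on $W$. Hence it preserves $\wR^\circ$ and multiplies weights by $p$.

\begin{definition}
The \textit{divided Jacobian} of a lift of Frobenius $\psi$ on $\wR^\circ$ is the matrix
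$$
J=\frac1p\Big(\frac{\partial\psi(z_i)}{\partial z_j}\Big)=\Delta+\Big(\frac{\partial\delta(z_i)}{\partial z_j}\Big).
$$
\end{definition}

By the chain rule, the invertibility of $J$ does not depend on the coordinates. The reduction of $J$ modulo $p$ depends only on the coordinates modulo $p$.

\begin{prop}\label{Jacobian}
The divided Jacobian of the power operation on $A^\circ$ satisfies
\begin{equation}\label{Jacobian equation}
\kappa=x\,b\,\kappa^{(p)}J
\end{equation}
over $\oR[x^{-1}]$. In particular, $J$ is invertible over $\wR^\circ$.
\end{prop}

\begin{proof}
Let $O=\pi_0(L_{K(1)}E_n)$. The map $\wR^\circ\to O$ commutes with $\psi$ and with the partial derivatives, and is injective modulo $p$. So we may check \eqref{Jacobian equation} in $O/p$.

Let $\mathbf G$ be the $p$-divisible group of the universal deformation over $\pi_0(E_n)$. Consider the total power operation modulo transfers,
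$$
P:\pi_0(E_n)\to E_n^0(B\Sigma_p)/\mathrm{tr}.
$$
By \cite{AHS} and \cite{Rezk}, it comes with an isogeny $\mathbf G\to P^*\mathbf G$ of degree $p$ over the target. This isogeny specializes to the relative Frobenius along the restriction map $E_n^0(B\Sigma_p)/\mathrm{tr}\to\pi_0(E_n)/p$.

For $L_{K(1)}E_n$ in place of $E_n$, the target of $P$ is $O$, and $P=\psi$. By base change, we obtain an isogeny $f:\mathbf G\to\psi^*\mathbf G$ over $O$ which lifts Frobenius. The isogeny $f'$ with $f'f=p$ then lifts Verschiebung.

Let $\mathbb D$ be the Dieudonn\'e module of $\mathbf G$ over $O$. The map $f^*:\psi^*\mathbb D\to\mathbb D$ is horizontal and preserves the Hodge lines. Choose a generator $e$ of the Hodge line lifting $e_1$. Since $f^*f'^*=p$, we have $f^*(\psi^*e)=pae$, where $a\equiv x^{-1}$ modulo $p$. On the quotient by the Hodge line, $f^*$ reduces modulo $p$ to $b$.

Now consider the equation $\nabla(f^*\psi^*e)=f^*(\nabla\psi^*e)$ modulo the Hodge line. Both sides are divisible by $p$, because $d\psi(z_i)=p\sum_jJ_{ij}\,dz_j$. Dividing by $p$ and reducing modulo $p$ gives $x^{-1}\kappa=b\,\kappa^{(p)}J$.

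All the matrices in this identity are defined over $\oR[x^{-1}]$, and $\kappa$ is invertible there. Hence so is $J$.
\end{proof}

\section{Algebraization}\label{Section 2}

By a \textit{coordinate system}, we mean homogeneous elements $z_i'\in z_i+x^2\wR$ of the same weights as the $z_i$. Then $z_1'\wR=x\wR$, and $\wR$ is also the $(p,z_1')$-adic completion of $\Z_p[z_1',\ldots,z'_{n-1}]$.

A coordinate system determines subrings
$$
R_{z'}=\Z_p[z'_1,\ldots,z'_{n-1}]^\wedge_p\subseteq\wR,\qquad
R^\circ_{z'}=R_{z'}[1/z_1']^\wedge_p\subseteq\wR^\circ.
$$
These inclusions remain injective modulo $p$. Separating the negative and non-negative powers of $z_1'$ shows that the sequence
\begin{equation}\label{MV}
0\to R_{z'}\to\wR\oplus R^\circ_{z'}\to\wR^\circ\to0
\end{equation}
is exact.

\subsection{Algebraization of Frobenius lifts}

\begin{theorem}\label{algebraization}
Let $\psi$ be a lift of Frobenius on $\wR^\circ$ which multiplies weights by $p$ and has invertible divided Jacobian. For every $m\ge2$, there is a coordinate system $z'\equiv z\pmod{x^m}$ such that $\psi(R^\circ_{z'})\subseteq R^\circ_{z'}$.
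\end{theorem}

The proof goes by successive approximation. We have
$$
\wR^\circ/p^j=(\Z/p^j)[z_2,\ldots,z_{n-1}]((x)),
$$
and we let $\ord_j(g)$ be the least exponent of $x$ occurring in $g$ modulo $p^j$. For vectors and matrices, we take the minimum over the entries. The key point is that $\delta$ multiplies large orders by $p$, up to a bounded error.

\begin{lemma}\label{estimate}
For every $j\ge1$ there is a constant $c_0$ such that $\ord_j(\delta g)\ge pl-c_0$ for all $l\ge0$ and $g\in x^l\wR$.
\end{lemma}

\begin{proof}
For any $h$, we have $\psi(h^{p^j})\equiv h^{p^{j+1}}$ modulo $p^{j+1}$. Every element of $\wR/p^{j+1}$ is a finite sum of elements $h^{p^j}z^\alpha$, with $h\in\wR$ and $0\le\alpha_i<p^j$. There are finitely many such $\alpha$, so $\ord_{j+1}$ is bounded below on $\psi(\wR)$.

Writing $l=p^ja+r$ with $0\le r<p^j$, we also have $\psi(x^l)\equiv x^{p(l-r)}\psi(x^r)$. Thus $\ord_{j+1}(\psi g)\ge pl-c_0$ for a suitable $c_0\ge0$. The claim follows from $p\delta g=\psi g-g^p$.
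\end{proof}

Below, a \textit{Laurent polynomial} is an element of $\Z_p[Z_1^{\pm1},Z_2,\ldots,Z_{n-1}]$. We apply $\delta$ to vectors entrywise.

\begin{lemma}\label{step}
Let $z$ be any coordinate system and let $j\ge0$. Suppose that $\delta z\equiv f(z)$ modulo $p^j$, for a vector $f$ of homogeneous Laurent polynomials. Then for every $m\ge2$, there are homogeneous Laurent polynomials $\tilde f\equiv f\pmod{p^j}$ and a coordinate system $z+c$, with $c\equiv0\pmod{x^m}$, such that
$$
\delta(z+c)\equiv\tilde f(z+c)\mod p^{j+1}.
$$
\end{lemma}

\begin{proof}
We work in the coordinates $z$, compute modulo $p^{j+1}$, and write $\ord=\ord_{j+1}$. Choose $c_0\ge0$ as in Lemma \ref{estimate} for $j+1$, and so large that $\ord(\delta z)\ge-c_0$ and $\ord(J^{-1})\ge-c_0$. We may assume that $m\ge2c_0+3$.

Choose $L\ge m+c_0+2$ larger than the $Z_1$-degree of $f$. Let $\tilde f$ lift the part of $\delta z$ of $x$-degree $<L$. Then $\tilde f\equiv f$ modulo $p^j$, and $e:=\delta z-\tilde f(z)$ has $\ord(e)\ge L$.

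We expand $\tilde f(z+c)$ by Taylor's formula, and $\delta(z+c)$ by the addition formula
\begin{equation}\label{addition}
\delta(a+a')=\delta a+\delta a'-\sum_{i=1}^{p-1}\frac1p\binom pi a^i(a')^{p-i}.
\end{equation}
Apart from $\delta c$, the terms linear in $c$ contribute $-(\Delta+\partial\tilde f)c=-(J-\partial e)c$. Therefore
$$
\delta(z+c)-\tilde f(z+c)=e+\delta c+(\partial e)c+Q(c)-Jc.
$$
Here $Q(c)=\sum_{|\alpha|\ge2}Q_\alpha c^\alpha$, with $\ord(Q_\alpha)\ge-c_0-|\alpha|$. So we need a fixed point of
$$
T(c)=J^{-1}\big(e+\delta c+(\partial e)c+Q(c)\big).
$$

The value of $\delta c$ modulo $p^{j+1}$ depends on $c$ modulo $p^{j+2}$, so we must fix lifts. Let $X$ be the set of vectors $c$ with $c_i\in x^m\wR$ of the weight of $z_i$, all of whose coefficients lie in $\{0,1,\ldots,p^{j+1}-1\}$. Reduction identifies $X$ with the set of such homogeneous vectors over $x^m\wR/p^{j+1}$. It is complete for the $x$-adic metric.

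Let $c,c'\in X$, with $\ord(c-c')=l\ge m$. By the choice of lifts, the entries of $c-c'$ lie in $x^l\wR$. Lemma \ref{estimate} and \eqref{addition} give the first of the estimates
\begin{align*}
\ord(\delta c-\delta c')&\ge l+m-c_0,\\
\ord(Q(c)-Q(c'))&\ge l+m-c_0-2,\\
\ord((\partial e)(c-c'))&\ge l+L-1,
\end{align*}
and the other two are immediate. Hence
$$
\ord(T(c)-T(c'))\ge l+m-2c_0-2>l.
$$
Moreover, $\ord(T(0))\ge L-c_0\ge m$, and $T$ respects the weights. So $T$ defines a contraction of $X$. Its fixed point is the desired $c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{algebraization}]
Apply Lemma \ref{step} repeatedly, starting with $z^{(0)}=z$ and $f_0=0$. We obtain coordinate systems $z^{(j)}$ and Laurent polynomials $f_j$ with
$$
\delta z^{(j)}\equiv f_j(z^{(j)})\pmod{p^j},\qquad
f_{j+1}\equiv f_j\pmod{p^j},\qquad
z^{(j+1)}\equiv z^{(j)}\pmod{x^{m+j}}.
$$
The $z^{(j)}$ converge $x$-adically to a coordinate system $z'$, and the $f_j$ converge $p$-adically to some $f$.

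For $i\ge j$, we have $\delta z^{(i)}\equiv f_j(z^{(i)})$ modulo $p^j$. By Lemma \ref{estimate} and \eqref{addition}, both sides are $x$-adically continuous modulo $p^j$. Letting $i\to\infty$, and then $j\to\infty$, gives $\delta z'=f(z')$.

Thus $\psi(z_i')\in R^\circ_{z'}$. The element $\psi(z_1')$ is a unit of this ring, since it is congruent to $(z_1')^p$. The claim follows.
\end{proof}

\subsection{Algebraization of the formal group law}

Next we move the formal group law of $A$ into the new polynomial subring.

\begin{prop}\label{FGL}
There is an integer $m$ with the following property. For every coordinate system $z'\equiv z\pmod{x^m}$, there exist a $\Gamma$-invariant $p$-typical orientation of $A$ and a generator $u\in\pi_2(A)$ of weight one such that
$$
\bar v_j\in R_{z'}\quad\text{for all }j,\qquad
\bar v_i\equiv z_i'\pmod p\quad\text{for }i<n,\qquad
\bar v_n=1.
$$
\end{prop}

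\begin{proof}
We start from the data of Proposition \ref{A}. We may multiply $u$ by a unit $t_0\in\wR$ of weight zero. We may also change the orientation by a strict isomorphism, with parameters $t_j\in\wR$ of weight $1-p^j$. This replaces $\bar v_j$ by $t_0^{1-p^j}\eta_R(v_j)(\bar v,t)$.

The right unit of $\BP_*\BP$ satisfies \cite[4.3.1]{Ravenel}, modulo $p$,
\begin{equation}\label{right unit}
\eta_R(v_1)\equiv v_1,\qquad
\eta_R(v_{j+1})\equiv v_1t_j^p-v_1^{p^j}t_j+g_j(v;t_1,\ldots,t_{j-1}),
\end{equation}
where $g_j(v;0)=v_{j+1}$. Note also that for $\epsilon\in x^l\oR$ with $l\ge2p^j$, the equation
\begin{equation}\label{AS}
xt^p-x^{p^j}t=\epsilon
\end{equation}
has a unique solution $t\in x^{l-p^j}\oR$. Indeed, $t\mapsto x^{-p^j}(xt^p-\epsilon)$ is a contraction of this ideal. The solution is homogeneous when $\epsilon$ is.

\textit{Step 1: modulo $p$.} Set $z_n'=1$. By Hensel's lemma, choose $t_0\equiv1\pmod{x^{m-1}}$ with $t_0^{p-1}=z_1/z_1'$. Then the new $\bar v_1$ is $z_1'$.

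For $j=1,\ldots,n-1$ in turn, the condition that the new $\bar v_{j+1}$ be $z'_{j+1}$ is an equation \eqref{AS} for $t_j$. If $m$ is large enough in terms of $p$ and $n$, then at each of these finitely many stages $\epsilon$ is divisible by $x^{2p^j}$. So all these equations can be solved.

For $j\ge n$, we only ask that the new $\bar v_{j+1}$ lie in $R_{z'}/p$. Since $\oR=R_{z'}/p+x^l\oR$ for every $l$, this too can be achieved by solving \eqref{AS}. We lift all the $t_j$ to homogeneous elements of $\wR$.

\textit{Step 2: modulo higher powers of $p$.} Suppose that $\bar v_j\in R_{z'}+p^r\wR$ for all $j$, where $r\ge1$. Apply a further change with $t_0=1+p^rs_0$ and $t_j=p^rs_j$. Modulo $p^{r+1}$, it adds $p^r\bar v_1s_0$ to $\bar v_1$. By \eqref{right unit}, it adds to $\bar v_{j+1}$ the element $-p^r\bar v_1^{p^j}s_j$, plus terms depending only on $s_0,\ldots,s_{j-1}$.

As $\bar v_1$ generates the ideal $x\oR$, we can choose $s_0,s_1,\ldots$ in turn so that $\bar v_j\in R_{z'}+p^{r+1}\wR$ for all $j$. These changes converge $p$-adically, and do not affect the $\bar v_j$ modulo $p$.

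Finally, $\bar v_n\in1+pR_{z'}$ has an $N$-th root in $1+pR_{z'}$. Multiplying $u$ by this root gives $\bar v_n=1$.
\end{proof}

\section{Gluing in the ordinary locus}\label{Section 3}

By Proposition \ref{Jacobian}, Theorem \ref{algebraization} applies to the power operation on $A^\circ$. Choose $z'$ as in that theorem, with $m$ as in Proposition \ref{FGL}. Then choose the orientation and the generator $u$ as in Proposition \ref{FGL}.

Until \S\ref{negative section}, we write $z$ for these new coordinates, and set $R=R_z$ and $R^\circ=R^\circ_z$. Thus $R^\circ$ is a $\delta$-subring of $\wR^\circ$, and $\bar v_j\in R$ for all $j$.

\subsection{The free periodic $K(1)$-local $\E$-ring}

Let $\mathbb P$ be the free $K(1)$-local $\E$-ring functor. Write $K^\vee_*(X)=\pi_*L_{K(1)}(\KU\ot X)$, let $\beta$ be the Bott class, and let $\Z_p\{y\}=\Z_p[y,\delta y,\delta^2y,\ldots]$ be the free $\delta$-ring. We use the following results of McClure, see \cite[Chapter IX]{BMMS} and \cite{Hopkins}.
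\begin{itemize}
\item For any even sphere, $K_0^\vee(\mathbb P(S^{2i}))$ is the $p$-completed free $\delta$-ring on the fundamental class, and $K_1^\vee$ vanishes. The Adams operations $\Z_p^\times$ act by $\delta$-ring maps.
\item The spectrum $\mathbb P(S^0)$ is the $K(1)$-local sum of copies of the sphere, indexed by the monomials in $y,\delta y,\delta^2y,\ldots$, where $y$ is the fundamental class.
\end{itemize}

Let $P=\mathbb P(S^2)[u^{-1}]$ be obtained by $K(1)$-locally inverting the fundamental class $u$. Set $\bar u=u/\beta\in K_0^\vee(P)$, and
$$
\lambda=\psi(\bar u)/\bar u.
$$

\begin{prop}\label{free periodic}
The element $\lambda$ comes from a unique class in $\pi_0(P)$, and
$$
\pi_*(P)\cong\Z_p\{\lambda\}[\lambda^{-1}]^\wedge_p[u^{\pm1}].
$$
\end{prop}

\begin{proof}
The ring $K_0^\vee(P)=\Z_p\{\bar u\}[\bar u^{-1}]^\wedge_p$ represents the group of invertible Witt vectors, with $\psi$ inducing the Witt vector Frobenius. The Adams operations act by translation by $\Z_p^\times$.

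The $\delta$-ring map $\Z_p\{\lambda\}[\lambda^{-1}]^\wedge_p\to K_0^\vee(P)$ corresponds to the Lang map $w\mapsto F(w)/w$. Over $\F_p$ and on Witt vectors of length $j$, the Lang map is a finite \'etale $(\Z/p^j)^\times$-torsor.

By Galois descent and passage to the limit, the higher continuous cohomology of $\Z_p^\times$ with coefficients in $K_*^\vee(P)$ vanishes. The invariants are $\Z_p\{\lambda\}[\lambda^{-1}]^\wedge_p[u^{\pm1}]$. The descent spectral sequence
$$
H^s(\Z_p^\times;K_t^\vee(P))\Rightarrow\pi_{t-s}(P)
$$
now gives the result.
\end{proof}

The unit $u\in\pi_2(A^\circ)$ determines an $\E$-map $P\to A^\circ$. Let $\Lambda\in\pi_0(A^\circ)$ be the image of $\lambda$. Replacing $u$ by $[\zeta]u$ multiplies $\lambda$ by $[\zeta]^{p-1}$, so $\Lambda$ is homogeneous of weight $p-1$.

To locate $\Lambda$, we use the Igusa tower. Let $\mathcal V$ be the degree zero part of
$$
\big(\KU_*\BP\ot_{\BP_*}(W\ot R^\circ[u^{\pm1}])\big)^\wedge_p.
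$$
This ring classifies isomorphisms between the multiplicative formal group and our height one formal group over $W\ot R^\circ$. Modulo each power of $p$, it is therefore an ind-finite \'etale $\Z_p^\times$-torsor over $W\ot R^\circ$.

By Landweber exactness, $K_0^\vee(A^\circ)$ is the completed base change of $\mathcal V$ to $\pi_0(A^\circ)$. In particular, $\mathcal V$ is a subring of $K_0^\vee(A^\circ)$, and this inclusion is injective modulo $p$. Taking invariants gives
\begin{equation}\label{invariants}
\mathcal V\cap\pi_0(A^\circ)=W\ot R^\circ.
\end{equation}

\begin{lemma}\label{Igusa}
The map $K_0^\vee(P)\to K_0^\vee(A^\circ)$ takes values in $\mathcal V$. Consequently, $\Lambda$ is a unit of $R^\circ$.
\end{lemma}

\begin{proof}
By \'etaleness, the lift of Frobenius on $W\ot R^\circ$ extends uniquely to a lift of Frobenius on $\mathcal V$. This extension and $\psi$ give two maps $\mathcal V\to K_0^\vee(A^\circ)$. They agree on $W\ot R^\circ$ and modulo $p$, so by \'etaleness they are equal.

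Hence $\mathcal V$ is a $p$-complete $\delta$-subring. It contains $\bar u^{\pm1}$, which proves the first claim. The second follows from \eqref{invariants}, since $\Lambda$ is fixed by the Galois group.
\end{proof}

\subsection{The ordinary part of the chart}

Let $S_W$ be the $p$-complete \'etale extension of the sphere with $\pi_0(S_W)=W$. Then $A$ is a $\Gamma$-equivariant $S_W$-algebra.

Consider $S_W$-modules with a semilinear $\Gamma$-action. For each weight $w$, the free object $S_W[\Gamma]$ has a retract $L_w$, free of rank one over $S_W$, such that homotopy classes of maps $\Sigma^tL_w\to X$ are the elements of weight $w$ in $\pi_t(X)$. We can therefore adjoin or kill homogeneous classes in equivariant $K(1)$-local $\E$-algebras over $S_W$. On underlying algebras, these are the usual operations.

\begin{cons}\label{ordinary construction}
Write $\delta z_i=f_i(z)$ with $f_i(z)\in R^\circ$. Let $\widetilde E$ be the free equivariant $K(1)$-local $\E$-algebra over $S_W$ on classes $u,z_1,\ldots,z_{n-1}$, of the same degrees and weights as in $A^\circ$, with $u$ and $z_1$ inverted. By Proposition \ref{free periodic},
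$$
\pi_*(\widetilde E)=W\{\lambda,z_1,\ldots,z_{n-1}\}[\lambda^{-1},z_1^{-1}]^\wedge_p[u^{\pm1}].
$$
This ring contains $R^\circ$, so we have homogeneous classes
$$
r_0=\lambda-\Lambda,\qquad r_i=\delta z_i-f_i(z)\quad(1\le i<n).
$$
Let $S_W\{r\}$ be the free equivariant $K(1)$-local $\E$-algebra on such classes. Define the $K(1)$-local pushout
$$
E^\circ=\widetilde E\ot_{S_W\{r\}}L_{K(1)}S_W,
$$
along the map which sends each $r_i$ to zero.

The evident map $\widetilde E\to A^\circ$ kills all the $r_i$. Choosing nullhomotopies, we obtain an equivariant $\E$-map $E^\circ\to A^\circ$.
\end{cons}

\begin{prop}\label{ordinary}
The map $E^\circ\to A^\circ$ identifies $\pi_*(E^\circ)$ with $W\ot R^\circ[u^{\pm1}]$. The chosen orientation of $A^\circ$ comes from $E^\circ$.
\end{prop}

\begin{proof}
By McClure's description of $\mathbb P(S^0)$, the $S_W\{r\}$-module $L_{K(1)}S_W$ is the completed quotient by the elements $\delta^jr_i$, for $j\ge0$ and $0\le i<n$. So $E^\circ$ is the completed quotient of $\widetilde E$ by these elements.

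Induction using \eqref{addition} shows that, modulo $p$,
\begin{align*}
\delta^jr_i&=\delta^{j+1}z_i+(\text{terms in }\delta^{\le j}z)\qquad(i\ge1),\\
\delta^jr_0&=\delta^j\lambda+(\text{terms in }\delta^{\le j}z\text{ and }\delta^{<j}\lambda).
\end{align*}
This is a triangular change of variables. Hence $\pi_0(\widetilde E)/p$ is the polynomial ring over $k\ot R^\circ/p$ on all the $\delta^jr_i$, with $\lambda=r_0+\Lambda$ inverted.

The $\delta^jr_i$ thus form a regular sequence modulo $p$. Since $\Lambda$ is a unit, the quotient is $k\ot R^\circ/p$. As $E^\circ$ is $p$-complete, the first claim follows.

The ring $P$ is even, so it has a complex orientation $t_P$, which induces orientations of $E^\circ$ and $A^\circ$. Write the chosen orientation of $A^\circ$ as $t=g(t_P)$, where $g$ is a power series over $\pi_*(A^\circ)$.

Over $K^\vee_*(A^\circ)$, both $t$ and $t_P$ are power series in the standard orientation of $\KU$, with coefficients in $\mathcal V[u^{\pm1}]$. For $t$ this is the definition of $\mathcal V$, and for $t_P$ it is Lemma \ref{Igusa}. So the coefficients of $g$ lie in $\mathcal V[u^{\pm1}]$. By \eqref{invariants}, they lie in $\pi_*(E^\circ)$.
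\end{proof}

\subsection{The main theorems}

Define a $\Gamma$-equivariant $\E$-ring $E_W$ by the pullback square
$$
\begin{tikzcd}
E_W\ar{r}\ar{d}&A\ar{d}\\
E^\circ\ar{r}&A^\circ.
\end{tikzcd}
$$

\begin{prop}\label{p-complete}
We have $\pi_*(E_W)\cong W[u_1,\ldots,u_{n-1}]^\wedge_p[u^{\pm1}]$, where $u_i$ has weight $1-p^i$ and $u$ has weight one. There is a $\Gamma$-invariant $p$-typical orientation of $E_W$ with $v_i=u_iu^{p^i-1}$ for $i<n$, and $v_n=u^{p^n-1}$.
\end{prop}

\begin{proof}
By Proposition \ref{ordinary} and the exact sequence \eqref{MV}, we have $\pi_*(E_W)=W\ot R[u^{\pm1}]$.

The chosen orientation of $A$ lifts to $E_W$, since its image in $A^\circ$ comes from $E^\circ$. The lift is unique, and hence invariant, because $E_W^*(\CP)\to A^*(\CP)$ is injective.

Set $u_i=\bar v_i$. These elements of $R$ are congruent to the $z_i$ modulo $p$, so $R=\Z_p[u_1,\ldots,u_{n-1}]^\wedge_p$.
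\end{proof}

It remains to undo the completion at $p$.

\begin{theorem}\label{local theorem}
There exists an $\E$-ring which is a form of $E(n)$.
\end{theorem}

\begin{proof}
Let $\widehat E=E_W^{h\Gamma}$. Its homotopy groups are the weight zero part of $\pi_*(E_W)$. By Proposition \ref{p-complete}, this is the degreewise $p$-completion of
$$
T_*=\Z_{(p)}[v_1,\ldots,v_n][v_n^{-1}].
$$

Let $T_\Q$ be the free rational $\E$-ring on classes $v_1,\ldots,v_n$, with $v_n$ inverted. The classes $v_i\in\pi_*(\widehat E)$ determine an $\E$-map $T_\Q\to\widehat E\ot\Q$. Set
$$
E=\widehat E\times_{\widehat E\ot\Q}T_\Q.
$$
The quotient $\pi_*(\widehat E)/T_*$ is rational, so $\pi_*(E)=T_*$.

An orientation of $\widehat E$ lifts to $E$ exactly when the coefficients of its logarithm lie in $T_*\ot\Q$. For the orientation of Proposition \ref{p-complete}, the logarithm is $\sum_j\ell_jt^{p^j}$. The coefficients $\ell_1,\ldots,\ell_n$ are rational polynomials in $v_1,\ldots,v_n$, so they lie in $T_*\ot\Q$.

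A strict isomorphism with parameters $t_j$ replaces $\ell_j$ by $\ell_j+t_j$, plus terms involving only $t_1,\ldots,t_{j-1}$. We have
$$
\pi_*(\widehat E)\ot\Q=\pi_*(\widehat E)+T_*\ot\Q.
$$
So we may take $t_1=\cdots=t_n=0$, and choose the remaining $t_j$ in turn so that all the new $\ell_j$ lie in $T_*\ot\Q$. This leaves $v_1,\ldots,v_n$ unchanged, and gives the required map $\BP\to E$.
\end{proof}

\begin{theorem}\label{integral theorem}
There exists an even periodic Landweber exact $\E$-ring $\mathcal E_n$ with
$$
\pi_*(\mathcal E_n)\cong\Z[u_1,\ldots,u_{n-1}][u^{\pm1}].
$$
For every prime $p$, its $p$-localization has a $p$-typical orientation with $v_i=u_iu^{p^i-1}$ for $i<n$, and $v_n=u^{p^n-1}$.
\end{theorem}

\begin{proof}
Let $U=\Z[u_1,\ldots,u_{n-1}]$. For each prime $p$, carry out the construction above, and let $E^{(p)}$ be the homotopy fixed points of $E_W$ under the Galois group. Then $\pi_*(E^{(p)})=U^\wedge_p[u^{\pm1}]$.

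Let $U_\Q$ be the free rational $\E$-ring on $u_1,\ldots,u_{n-1}$ in degree zero and $u$ in degree two, with $u$ inverted. The classes of the same names in the rings $E^{(p)}$ define the lower map in a pullback square of $\E$-rings
$$
\begin{tikzcd}
\mathcal E_n\ar{r}\ar{d}&\prod_pE^{(p)}\ar{d}\\
U_\Q\ar{r}&\big(\prod_pE^{(p)}\big)\ot\Q.
\end{tikzcd}
$$
Since $U$ is a free abelian group, the quotient $(\prod_pU^\wedge_p)/U$ is rational. Hence $\pi_*(\mathcal E_n)=U[u^{\pm1}]$.

Comparing homotopy groups shows that $(\mathcal E_n)_{(p)}$ is the pullback of $E^{(p)}$ and $U_\Q$ over $E^{(p)}\ot\Q$. The orientation is therefore obtained as in the proof of Theorem \ref{local theorem}.

At each prime, the sequence $p,v_1,\ldots,v_{n-1}$ is regular and $v_n$ is a unit. So $\mathcal E_n$ is Landweber exact.
\end{proof}

\begin{corollary}\label{chart corollary}
For every prime $p$, the map $\Spec((\mathcal E_n)_{(p)})\to\Mn$ is faithfully flat.
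\end{corollary}

\begin{proof}
By \cite[Proposition 3.2.4]{Gregoric}, this holds for every even periodic $p$-local Landweber exact $\E$-ring of height $n$.
\end{proof}

\begin{remark}
This chart has the least possible dimension. Indeed, Landweber exactness at height $n$ requires a regular sequence $p,v_1,\ldots,v_{n-1}$ of length $n$.
\end{remark}

\begin{corollary}\label{smooth corollary}
Let $R'$ be an \'etale algebra over $\Z[y_1,\ldots,y_d]$, with $d\ge n-1$. Then there is an even periodic Landweber exact $\E$-ring with $\pi_0=R'$, for which $\bar v_1,\ldots,\bar v_n$ are $y_1,\ldots,y_{n-1},1$ at every prime.
\end{corollary}

\begin{proof}
The $\E$-ring $\mathcal E_n\ot\Sigma^\infty_+\mathbf N^{d-n+1}$ realizes the polynomial ring. \'Etale algebras over $\pi_0$ lift uniquely to $\E$-algebras by \cite[Theorem 7.5.0.6]{HA}.
\end{proof}

\subsection{The classical generators}\label{negative section}

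We now return to the original coordinates $z$ of Section \ref{Section 1}, and show that changing them was necessary.

\begin{theorem}\label{negative theorem}
Let $n\ge2$. The classical form of $E(n)$ admits no $\E$-structure refining its homotopy ring structure.
\end{theorem}

\begin{proof}
Suppose that it does. The $K(n)$-localization of $E(n)$ has a unique $\E$-structure \cite{BR}, so the standard map $E(n)\to E_n$ is an $\E$-map. It sends $v_i$ to $u_iu^{p^i-1}$ for $i<n$, and $v_n$ to $u^N$, where the $u_i$ are Lubin--Tate coordinates. By Lemma \ref{Hazewinkel} and Proposition \ref{A}, we have $u_i\equiv z_i$ modulo $p$.

The image of $\pi_0(L_{K(1)}E(n))$ in $\pi_0(L_{K(1)}E_n)$ is stable under $\psi$. It contains the elements $u_i^N$, and is contained in $\Z_p[u_1^{\pm1},u_2,\ldots,u_{n-1}]^\wedge_p$. Differentiating $\psi(u_i^N)$, dividing by $p$ and reducing modulo $p$, we find that
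$$
Nz_i^{p(N-1)}J_{ij}\in\F_p[z_1^{\pm1},z_2,\ldots,z_{n-1}].
$$
So the entries of $J$ modulo $p$ are rational functions of the $z_i$.

Equations \eqref{KS equation} and \eqref{Jacobian equation} together give $\kappa(1-J^{-1}\Delta)=1$. Hence the entries of $\kappa$ are rational functions as well. Being power series, they are regular at the origin. We may therefore set $z_2=\cdots=z_{n-1}=0$, and obtain rational functions of $x$ which are regular at $x=0$.

Let $c_1,\ldots,c_{n-1}$ be the resulting entries of the first column of $\kappa$. Equation \eqref{KS equation} reads
$$
c_1=1-x^{p+1}c_{n-1}^p,\qquad c_{i+1}=x^pc_i^p\quad(1\le i<n-1).
$$
Eliminating the other entries, we get
$$
c_1=1-x^{1+p+\cdots+p^{n-1}}c_1^{p^{n-1}}.
$$
Comparing orders of poles shows that $c_1$ has no pole at any $x\ne0$. It is thus a polynomial, and it is nonzero. But then the right-hand side has larger degree than the left, a contradiction.
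\end{proof}

\begin{remark}
In Step 1 of the proof of Proposition \ref{FGL}, we may enlarge $m$ and keep any finite number of the elements $\bar v_{n+1},\bar v_{n+2},\ldots$ equal to zero modulo $p$. So the formal group law of the $\E$-ring $\widehat E$ can be made to agree modulo $p$ with the classical one to any prescribed finite order.
\end{remark}

\end{document}
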